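\documentclass[aps,prb,preprint]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\dfc}{\operatorname{def}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Energy barriers and off-equilibrium dynamics in the two-dimensional spin glass model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the barrier exponent of the two-dimensional Edwards--Anderson model with Gaussian couplings is zero. In a planar $L\times L$ sample, with probability tending to one, every configuration can be led to a ground state by single spin flips without raising its energy by more than $C(\ln L)^2$, while some configurations need at least $2(\ln L)^{1/2}$. This establishes, as an upper bound and up to one factor $\ln L$, the logarithmic barrier law inferred from simulations by Kisker, Santen, Schreckenberg and Rieger. We then consider a quench to a temperature $T$ at times $t=e^{b/T}$. In the limit $L\to\infty$ followed by $T\to0$, the excess energy density and the remanent magnetization are at most $Ce^{-c\sqrt b}$, and regions of linear size of order $e^{c\sqrt b}$ are fully relaxed. The relaxation is therefore faster than every power of $T\ln t$, which excludes the activated scaling of the droplet theory in two dimensions.
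\end{abstract}

\maketitle

\section{Introduction}

A spin glass that has been cooled rapidly keeps evolving for as long as one observes it \cite{by,lundgren}. The pace of this aging is set by the energy barriers that must be crossed to rearrange a region of linear size $L$. The droplet theory \cite{fh} assumes barriers $B(L)\sim L^{\psi}$ with $0<\psi\le d-1$. Domains then grow like $(T\ln t)^{1/\psi}$, and the remanent magnetization decays like a power of $T\ln t$.

Kisker, Santen, Schreckenberg and Rieger \cite{kssr}, continuing Refs.~\cite{rieger,rss}, found that simulations in two and three dimensions are described more consistently by powers of $t$, with exponents proportional to $T$. They traced this to the law $B(L)\sim\ln L$ and left its explanation as an open problem.

The question has remained unsettled even in two dimensions (2D). Experiments on a layered magnet were interpreted with $\psi$ close to the upper bound $1$ \cite{dekker}, which is also the value on a hierarchical lattice \cite{dm}. Amoruso, Hartmann and Moore \cite{ahm} obtained the numerical bounds $0.25<\psi<0.54$ for the reversal of a ground state, and Monthus and Garel \cite{mg} conjectured $\psi\approx0.64$. On the other hand, simulations over twelve decades in time are best described by critical dynamics \cite{fernandez}, and recent experiments on films are fitted by algebraic growth \cite{lok}.

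In this paper we decide the question for the 2D Gaussian model. We show that the largest barrier $B_L$ of an $L\times L$ sample satisfies
\begin{equation}
 2\sqrt{\ln L}\le B_L\le C(\ln L)^2
\end{equation}
with probability tending to one. Thus barriers diverge, but $\psi=0$. The upper bound covers all metastable states as well as the reversal of the ground state. From the same construction we obtain bounds on the dynamics after a quench that hold in arbitrarily large systems. All results are proved, and no numerical data are used.

The paper is organized as follows. Section \ref{model} defines the model and its dual description. Section \ref{defects} bounds the energy of a pair of defects, and Sec.~\ref{barriers} turns this into a bound on barriers. Section \ref{energy} treats the energy after a quench, and Sec.~\ref{growth} the remanent magnetization and the growth of domains.

\section{The two-dimensional spin glass model}\label{model}

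We place $N=L^2$ spins $S_i=\pm1$ on an $L\times L$ square lattice, with energy
\begin{equation}
 H(S)=-\sum_{\langle ij\rangle}J_{ij}S_iS_j .
\end{equation}
The $J_{ij}$ are independent standard Gaussian variables, $[\cdots]_{av}$ is the average over them, and $E_0=\min H$. Let $S^i$ be $S$ with spin $i$ flipped. We use the Glauber dynamics of Ref.~\cite{kssr} in continuous time, so that spin $i$ flips at rate
\begin{equation}
 p_i(S)=\frac{1}{1+\exp\{(H(S^i)-H(S))/T\}} .
\end{equation}
The letters $c,C$ denote positive absolute constants that may change from line to line.

In Secs.~\ref{energy} and \ref{growth} the boundary conditions are periodic. Until then they are \emph{planar}, by which we mean free, cylindrical, or fixed. In the fixed case the sample is surrounded by frozen $+$ spins, which we merge into one vertex $o$. In the other two cases we take $L\ge3$ and let $o$ be any spin. The interaction graph is then planar and 2-connected, and so is its dual graph $G$. The edges $e$ of $G$ correspond to bonds and its faces to spins. We draw $o$ as the outer face. Every other face is bounded by at most four edges. For a set $I$ of faces, $\partial I$ is the set of edges that separate $I$ from its complement. Paths and cycles are always self-avoiding.

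A bond configuration $s$ assigns $s_e=\pm1$ to each edge. Its set of \emph{defects} $\dfc(s)$ consists of the vertices $v$ of $G$ with $\prod_{e\ni v}s_e=-1$. Through $s_e=S_iS_j$, the spin configurations with $S_o=+1$ correspond one-to-one to the $s$ without defects. Reversing $s$ along a cycle preserves the defects, and reversing it along a path toggles them at the two ends. For vertices $a,a'$ of $G$ put
\begin{equation}
 D(a,a')=\min\{-J\cdot s:\ \dfc(s)=\{a\}\triangle\{a'\}\}-E_0 ,
\end{equation}
where $\triangle$ is the symmetric difference, and let
\begin{equation}
 K=\max\Big\{\max_{a,a'}|D(a,a')|,\ 2\max_e|J_e|\Big\}.
\end{equation}

Let $S^0$ be the ground state with $S^0_o=+1$ and $s^0$ its bond configuration. Give the edges the weights $w_e=2J_es^0_e$. Reversing $s^0$ on an edge set $X$ produces the energy $E_0+w(X)$, where $w(X)=\sum_{e\in X}w_e$. Hence
\begin{equation}\label{lower}
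 w(\text{cycle})\ge0,\qquad w(\text{path})\ge-K .
\end{equation}
A set $X$ realizing $D(a,a')$ is an edge-disjoint union of cycles and a path from $a$ to $a'$. By (\ref{lower}) this path has weight at most $K$. We call it a \emph{geodesic}. Applying (\ref{lower}) to its two end portions gives
\begin{equation}\label{upper}
 w(\text{subpath of a geodesic})\le3K .
\end{equation}
This is the matching description of planar spin glasses \cite{bieche}. Weights without negative cycles were studied by Seb\H{o} \cite{sebo}, and optimized defect energies recently in Ref.~\cite{pandey}.

\section{Defect energies in the 2D model}\label{defects}

In a ferromagnet $K$ is of order $L$. In the spin glass it is much smaller. Let $R(a,a')$ be the effective resistance in $G$ when every edge is a unit resistor.

\begin{lemma}\label{lemK}
For all vertices $a,a'$,
\begin{equation}\label{expD}
 \big[e^{\pm D(a,a')/12}\big]_{av}\le e^{R(a,a')/7}.
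\end{equation}
Consequently, for every $q>0$ there is a constant $C_q$ such that, for $L\ge2$, we have $K\le C_q\ln L$ with probability at least $1-L^{-q}$.
\end{lemma}

The proof combines Stein's equation \cite{stein} with the degree formula for a nonlinear shift of a Gaussian measure \cite{uz}. The property specific to our problem is that the Jacobian of the shift can be computed exactly.

\begin{proof}
We may assume that the numbers $J\cdot z$, with all $z_e\in\{0,\pm1\}$, are distinct. This holds on an open set of full measure. Fix $a$ and orient the edges arbitrarily.

\emph{Step 1: cavity fields.} Let $e$ run from $v$ to $v'$. Minimize $-\sum_{e'\ne e}J_{e'}s_{e'}$ subject to $s_e=+1$, once with defect set $\{a\}\triangle\{v\}$ and once with defect set $\{a\}\triangle\{v'\}$. Both are feasible because $G-e$ is connected. Call the minima $\alpha_e,\tilde\alpha_e$ and the minimizers $s^e,\tilde s^e$. Put
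\[
 m_e=\tfrac12(\tilde\alpha_e+\alpha_e),\qquad \Phi_e=\tfrac12(\tilde\alpha_e-\alpha_e).
\]
These are Lipschitz functions of $J$ that do not depend on $J_e$. Considering both values of $s_e$, we find
\begin{align*}
 E_0+D(a,v)&=\min(\alpha_e-J_e,\tilde\alpha_e+J_e)=m_e-|J_e+\Phi_e|,\\
 E_0+D(a,v')&=\min(\tilde\alpha_e-J_e,\alpha_e+J_e)=m_e-|J_e-\Phi_e| .
\end{align*}
Therefore
\begin{equation}\label{grad}
 D(a,v')-D(a,v)=\chi(J_e,\Phi_e),\qquad \chi(x,\phi)=|x+\phi|-|x-\phi| .
\end{equation}

\emph{Step 2: the derivatives of the cavity fields.} The edge set on which $s^e$ and $\tilde s^e$ differ has odd degree exactly at $v$ and $v'$. It contains no cycle, since reversing both configurations on such a cycle would preserve the sum of their energies and give new minimizers. So it is a path, and together with $e$ it forms a cycle $\Gamma_e$. Let $z^e$ equal $s^e$ off $\Gamma_e$ and $0$ on $\Gamma_e$. Then, locally in $J$,
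\begin{equation}\label{phi}
 m_e=-J\cdot z^e,\qquad \Phi_e=\sum_{e'\in\Gamma_e\setminus e}J_{e'}s^e_{e'} .
\end{equation}

Let $e'\in\Gamma_e$. Reverse $s^e$ along an arc of $\Gamma_e$ from the tail of $e$ to the tail of $e'$. If the value on $e'$ is now $-1$, also reverse all of $\Gamma_e$. The result is a candidate for $s^{e'}$, and reversing it on $\Gamma_e\setminus e'$ gives a candidate for $\tilde s^{e'}$. The mean energy of the two candidates is $-J\cdot z^e$. Thus $m_{e'}\le m_e$, and in case of equality the candidates are the minimizers.

By (\ref{phi}), the matrix $\partial\Phi_e/\partial J_{e'}$ is therefore block triangular when the edges are sorted by $m_e$. Edges with equal $m_e$ have equal $z^e$, so a diagonal block consists of edges $e_1,\dots,e_k$ with a common cycle $\Gamma$. Number them in order around $\Gamma$, and suppose first that they all point in the direction of traversal. Put $\epsilon_i=s^{e_1}_{e_i}$. The construction just given produces $s^{e_i}$ from $s^{e_1}$ by reversing an arc that contains $e_1,\dots,e_{i-1}$ and then multiplying by $\epsilon_i$ on $\Gamma$. Hence $s^{e_i}_{e_j}=\epsilon_i\epsilon_j\sgn(j-i)$ for $j\neq i$. Changing the orientation of $e_i$ only changes the sign of $\Phi_{e_i}$. In general the block is thus
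\begin{equation}\label{block}
 \frac{\partial\Phi_{e_i}}{\partial J_{e_j}}=\omega_i\,\epsilon_i\epsilon_j\sgn(j-i),\qquad \omega_i=\pm1 .
\end{equation}

The principal minors of the antisymmetric matrix $\sgn(j-i)$ are $0$ for odd size and $1$ for even size, where the Pfaffian is $1$. Expanding in principal minors, we obtain for $d_i>|y_i|$
\begin{equation}\label{det}
 \det\big(d_i\delta_{ij}+y_i\epsilon_i\epsilon_j\sgn(j-i)\big)
 =\tfrac12\prod_i(d_i+y_i)+\tfrac12\prod_i(d_i-y_i)
 \ge\prod_i\sqrt{d_i^2-y_i^2}.
\end{equation}

\emph{Step 3: a change of variables.} The $C^1$ function
\[
 u(x,\phi)=e^{x^2/2}\int_x^\infty\chi(y,\phi)e^{-y^2/2}dy
 =\int_0^\infty\chi(x+r,\phi)e^{-xr-r^2/2}dr
\]
solves $xu-u_x=\chi$, where subscripts denote derivatives. It is even in $x$ and odd in $\phi$, and
\begin{equation}\label{ubound}
 |u|\le2,\qquad |u_x|\le3,\qquad |u_\phi|\le3 .
\end{equation}
To check this, take $x,\phi\ge0$, where $\chi=2\min(x,\phi)$. The first integral gives $0\le u\le2$ and the second gives $0\le u_\phi\le\sqrt{2\pi}$. Differentiating the second integral in $x$ gives a difference of two nonnegative terms. Each is at most $\sqrt{2\pi}$, because $\int_0^\infty r(x+r)e^{-xr-r^2/2}dr=\int_0^\infty e^{-xr-r^2/2}dr\le\sqrt{\pi/2}$.

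For fixed numbers $|\eta_e|\le1/12$ define $\Psi(J)_e=J_e-\eta_eu(J_e,\Phi_e)$. The map $\Psi$ is Lipschitz and differs from the identity by a bounded map. With $\gamma$ the Gaussian density of $J$, this implies
\begin{equation}\label{degree}
 \int\gamma(\Psi(J))\det\Psi'(J)\,dJ=1 .
\end{equation}
For smooth $\Psi$ this is the change of variables formula for a proper map of degree one. The Lipschitz case follows by mollifying $\Psi$, since the derivatives then converge boundedly almost everywhere.

The matrix $\Psi'$ is block triangular. By (\ref{block}) its diagonal blocks have the form (\ref{det}), with $d_e=1-\eta_eu_x$ and $y_e=\pm\eta_eu_\phi$. We have $|\eta_e(u_x\pm u_\phi)|\le1/2$, and $\ln(1-y)\ge-y-y^2$ for $|y|\le1/2$. With all functions evaluated at $(J_e,\Phi_e)$, it follows that
\[
 \det\Psi'\ge\exp\sum_e(-\eta_eu_x-18\eta_e^2),\qquad
 \frac{\gamma(\Psi(J))}{\gamma(J)}\ge\exp\sum_e(\eta_eJ_eu-2\eta_e^2).
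\]
Inserting both in (\ref{degree}) gives
\begin{equation}\label{subg}
 \Big[\exp\sum_e\eta_e\chi(J_e,\Phi_e)\Big]_{av}\le\exp\Big(20\sum_e\eta_e^2\Big).
\end{equation}

\emph{Step 4: the electrical current.} Let $\theta$ be the unit current from $a$ to $a'$, so that $|\theta_e|\le1$ and $\sum_e\theta_e^2=R(a,a')$. By (\ref{grad}) and current conservation, $\sum_e\theta_e\chi(J_e,\Phi_e)=D(a,a')$. Taking $\eta=\pm\theta/12$ in (\ref{subg}) proves (\ref{expD}).

Any two vertices of a rectangular grid with $L$ or $L+1$ vertices on each side are at resistance at most $C\ln L$ \cite{lp}. The graph $G$ arises from such a grid by identifying vertices, dropping loops and adding edges, none of which increases resistances. Markov's inequality and a union bound over the pairs $a,a'$ and the couplings give $\mathrm{Prob}(K>x)\le CL^Ce^{-x/12}$, which proves the second claim.
\end{proof}

\section{Energy barriers in the 2D model}\label{barriers}

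Let $B_L$ be the smallest number such that every configuration $S$ can be joined to every ground state by single spin flips without the energy exceeding $H(S)+B_L$. For free and cylindrical boundaries it bounds the barrier between the two ground states. It also governs the slowest relaxation: for a fixed sample, the inverse spectral gap $\tau$ of the dynamics obeys $T\ln\tau\to B_L$ as $T\to0$ \cite{hs}.

\begin{theorem}\label{thmB}
For planar boundary conditions and arbitrary couplings,
\begin{equation}\label{detB}
 B_L\le B^*:=130\,K\log_2(2N).
\end{equation}
For Gaussian couplings and every $q>0$ there is a constant $C_q$ such that, for all large $L$, with probability at least $1-L^{-q}$,
\begin{equation}\label{mainB}
 2\sqrt{\ln L}\le B_L\le C_q(\ln L)^2 .
\end{equation}
\end{theorem}

The main task is to find a good order in which to flip the spins of a domain. For positive edge lengths this is the problem of sweeping a disk by short curves, for which Har-Peled \emph{et al.} \cite{hp} obtained a logarithmic overhead by cutting along shortest paths. Our weights have both signs, so geodesics need not form a tree and $w$ is not subadditive. We therefore keep every boundary divided into a bounded number of pieces, an idea used for planar graphs by Pilipczuk and Siebertz \cite{ps}.

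\begin{lemma}\label{lemO}
Let $\Omega$ be the set of the $n$ faces enclosed by a cycle of $G$. These faces can be ordered so that every interval $I$ of the order satisfies
\begin{equation}\label{order}
 |w(\partial I\setminus\partial\Omega)|\le112K\log_2(2n),\qquad
 w(\partial I\cap\partial\Omega)\ge-16K\log_2(2n).
\end{equation}
\end{lemma}

\begin{proof}
A \emph{chord} of a cycle $\Gamma$ is a path that joins two distinct vertices of $\Gamma$ and otherwise lies strictly inside it. We call a chord \emph{light} if all its subpaths have $|w|\le7K$.

\emph{Step 1: light chords.} Fix a vertex on the outer face and a geodesic from each vertex to it. For $v$ on or inside $\Gamma$, let $Q_v$ be the initial part of its geodesic up to the first vertex $\hat v$ on $\Gamma$. In particular $\hat v=v$ for $v\in\Gamma$.

Suppose that an edge strictly inside $\Gamma$ has ends $x,y$ with $\hat x\ne\hat y$. If $Q_x$ and $Q_y$ are disjoint, they form a chord together with this edge. Otherwise we get a chord by following $Q_x$ backwards from $\hat x$ until it first meets $Q_y$, and then following $Q_y$ to $\hat y$. In both cases a subpath of the chord consists of at most two subpaths of geodesics and one edge. By (\ref{lower}) and (\ref{upper}), $\hat x$ and $\hat y$ are joined by a light chord.

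\emph{Step 2: splitting a region.} Suppose that $\Gamma$ encloses more than one face and is divided into at most eight paths, called \emph{pieces}. We claim that some light chord splits it into two cycles which again have at most eight pieces, each being the chord or a subpath of an old piece.

If $\Gamma$ has fewer than eight edges, any light chord will do. One exists: by 2-connectivity $\Gamma$ has some chord, and $\hat v$ must change across one of its edges.

Otherwise subdivide until there are exactly eight pieces. Regard $\Gamma$ as a circle of circumference $1$ on which each piece has length $1/8$, shared equally among its edges. Assume that for every edge $xy$ on or inside $\Gamma$ the distance between $\hat x$ and $\hat y$ on the circle is less than $1/4$. Assign to the directed edge the displacement from $\hat x$ to $\hat y$, taken in $(-1/4,1/4)$. Around a face the displacements add up to an integer. This integer is zero, because the face has at most four edges. Summing over the enclosed faces, we find that the displacements around $\Gamma$ add up to zero. But they add up to $\pm1$, a contradiction.

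Hence some edge has $\hat x$ and $\hat y$ at distance at least $1/4$. It does not lie on $\Gamma$, so Step 1 supplies a light chord from $\hat x$ to $\hat y$. Each of the two arcs between these points has length at most $6/8$ and contains edges of at most seven pieces. With the chord this makes at most eight.

\emph{Step 3: the order.} Divide $\partial\Omega$ into two pieces and split repeatedly until only single faces remain. This gives a binary tree of regions. The chords used are edge-disjoint from each other and from $\partial\Omega$. Every region is bounded by at most eight pieces, each a subpath of a chord or of $\partial\Omega$.

Order the faces by listing, at every split, the larger part first, with ties broken arbitrarily. On the way from $\Omega$ down to a given face we enter the second part at most $\log_2n$ times. Every initial segment of the order is therefore a disjoint union of at most $\log_2(2n)$ regions of the tree.

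An interval $I$ is the symmetric difference of two initial segments. So $\partial I$ is a sum modulo 2 of at most $16\log_2(2n)$ pieces. A sum modulo 2 of $k$ subpaths of one path is a disjoint union of at most $k$ subpaths. The same holds on a cycle, unless the sum is the whole cycle. The first inequality in (\ref{order}) now follows because the chords are light, and the second follows from (\ref{lower}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By spin reversal symmetry we may take the target ground state to be $S^0$, with $S_o^0=+1$. If $S_o=-1$, we first flip $o$, which costs at most $4K$.

Define the \emph{clusters} of $S$ as the maximal connected sets of spins on which $S_iS^0_i$ is constant. The bond configuration of $S$ differs from $s^0$ exactly on the edges between different clusters. If $S\ne S^0$, let $\Omega$ be a cluster at maximal distance from the cluster of $o$ in the adjacency graph of clusters. Both $\Omega$ and its complement are connected, so by planar duality $\partial\Omega$ is a cycle enclosing $\Omega$. Flipping a set $I\subset\Omega$ changes the energy by
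\begin{equation}\label{change}
 w(\partial I\setminus\partial\Omega)-w(\partial I\cap\partial\Omega).
\end{equation}

Flip the spins of $\Omega$ in the order of Lemma \ref{lemO}. On the way the energy rises by at most $128K\log_2(2N)$. At the end it has changed by $-w(\partial\Omega)\le0$, and there are fewer clusters. Repeating this leads to $S^0$ and proves (\ref{detB}). Lemma \ref{lemK} then gives the upper bound in (\ref{mainB}).

For the lower bound choose $cL^2$ disjoint groups of bonds in the bulk, each made of a bond $\langle ij\rangle$ and its six neighbors. For large $L$, a group has probability at least $1/L$ to have $|J_{ij}|\ge3+\sqrt{\ln L}$ and all six other couplings in $[-1,1]$. Such a group thus exists with probability at least $1-e^{-cL}$, and its central bond is satisfied in $S^0$. Let $S$ minimize $H$ subject to $S_i=-S^0_i$ and $S_j=-S^0_j$. On any route from $S$ to $S^0$, the first flip of $i$ or $j$ starts at an energy of at least $H(S)$ and costs at least $2\sqrt{\ln L}$.
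\end{proof}

The positive exponents quoted in the introduction therefore cannot describe the asymptotic barriers of this model. They are not surprising as effective exponents: the slope of $\ln L$ in a log-log plot lies between $0.27$ and $0.44$ for $10\le L\le40$.

To use the construction inside a large system we must allow the surrounding spins to depend on the couplings. Lemma \ref{lemK} does not apply to such boundary conditions. The next lemma shows that it is enough to know $K$ for $+$ boundary spins.

\begin{lemma}\label{lemT}
Let $\Lambda$ be a square surrounded by arbitrary frozen spins, and let $H'$ be the resulting energy. Let $B^*$ be the quantity (\ref{detB}) for $\Lambda$ with $+$ boundary spins, and let $W$ be the sum of $|J_e|$ over the bonds leaving $\Lambda$. Then every $S$ can be joined by single flips, without exceeding $H'(S)+2B^*$, to some $S'$ with
\[
 H'(S')\le\min H'+4W+2B^* .
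\]
\end{lemma}

\begin{proof}
Let $H$, $S^0$, $w$ and the clusters refer to $+$ boundary spins. Then $H'=H+\sum_ih_iS_i$, where $h$ is supported on the neighbors of $o$ and $\sum_i|h_i|\le2W$. In particular $H'(S^0)\le\min H'+4W$.

A cluster at distance two or more from the cluster of $o$ contains no neighbor of $o$ and does not feel $h$. As long as such clusters exist we proceed as in the proof of Theorem \ref{thmB}. We arrive at some $\tilde S$ with $H'(\tilde S)\le H'(S)$, in which all other clusters $\Omega_1,\Omega_2,\dots$ are adjacent to the cluster of $o$. They all have $\tilde S_iS_i^0=-1$, so no two of them are adjacent, and each is enclosed by a cycle.

Concatenate their orders from Lemma \ref{lemO} into one list $i_1,\dots,i_n$. For $i\in\Omega_k$ put $a(i)=-w(\partial\{i\}\cap\partial\Omega_k)-2h_i\tilde S_i$, and let $A_j=a(i_1)+\dots+a(i_j)$, with $A_0=0$. Then $A_n=H'(S^0)-H'(\tilde S)$. By (\ref{change}) and (\ref{order}), flipping $i_{j+1},\dots,i_{j'}$ in $\tilde S$ changes $H'$ by at most $A_{j'}-A_j+2B^*$, since at most two clusters are flipped partially.

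Choose $j$ with $A_j$ maximal and flip $i_{j+1},\dots,i_n$ in turn. The energy never exceeds $H'(\tilde S)+2B^*$. Since $A_j\ge0$, it ends at or below $H'(\tilde S)+A_n+2B^*=H'(S^0)+2B^*$.
\end{proof}

\section{Relaxation of the energy in the 2D model}\label{energy}

From now on the boundary conditions are periodic, $L\ge3$, $0<T\le1$ and $t\ge1$. Let $\mu_t$ be the distribution of $S(t)$ for given couplings and $\langle\cdots\rangle_t$ the corresponding average. The excess energy density is
\begin{equation}
 \varepsilon(t)=\frac1N\big[\langle H\rangle_t-E_0\big]_{av}.
\end{equation}

\begin{theorem}\label{thmE}
For every initial distribution,
\begin{equation}\label{delta}
 \varepsilon(t)\le C\delta,\qquad\text{where}\quad
 \delta=\exp\big(-c\sqrt{T\ln t}\,\big)+\sqrt T+\frac1L .
\end{equation}
\end{theorem}

The proof uses the decrease of the free energy \cite{holley} and a local form of the path argument of Ref.~\cite{hs}.

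\begin{proof}
\emph{Step 1: a time with small dissipation.} Let $F(t)=\langle H\rangle_t-T\Ent(\mu_t)$, where $\Ent$ is the Shannon entropy. To an unordered pair $\{S,S^i\}$ attach the fluxes $j=\mu_t(S)p_i(S)$ and $j'=\mu_t(S^i)p_i(S^i)$. Let $\mathcal I_i(t)$ be the sum of $(\sqrt j-\sqrt{j'})^2$ over the pairs with given $i$. By detailed balance,
\[
 -F'(t)=T\sum_{\text{pairs}}(j-j')\ln(j/j')\ge4T\sum_i\mathcal I_i(t).
\]
Moreover $[F(0)-F(t)]_{av}\le2\sum_e[|J_e|]_{av}+N\ln2\le4N$. So there is a nonrandom time $t'\in[0,t]$ with
\begin{equation}\label{diss}
 \sum_i[\mathcal I_i(t')]_{av}\le\frac{N}{Tt}.
\end{equation}

\emph{Step 2: one square.} Let $\Lambda$ be an $\ell\times\ell$ square with $2\le\ell\le L-1$, and put $n=\ell^2$. Let $\Delta_\Lambda(S)\ge0$ be the largest decrease of $H(S)$ obtainable by changing only spins in $\Lambda$. By Lemma \ref{lemK} we can choose an absolute constant $C_1$ such that, with probability at least $1-1/n$, the quantity $2B^*$ of Lemma \ref{lemT} is at most $B:=C_1(\ln\ell)^2$. In that case we call $\Lambda$ good.

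For good $\Lambda$ consider the set
\[
 \mathcal A=\{S:\ \Delta_\Lambda(S)>4W+B+2nT\}.
\]
By Lemma \ref{lemT}, each $S\in\mathcal A$ is joined by flips in $\Lambda$ to some $S'$ with $H(S')\le H(S)-2nT$, at energies not above $H(S)+B$. After erasing loops the route has at most $2^n$ steps.

Let $\pi$ be the Gibbs measure at temperature $T$ and $g=\sqrt{\mu_{t'}/\pi}$. A step $\{U,U^i\}$ of the route satisfies
\[
 (\sqrt j-\sqrt{j'})^2=\frac{\pi(U)\pi(U^i)}{\pi(U)+\pi(U^i)}\big(g(U)-g(U^i)\big)^2
 \ge\tfrac12e^{-B/T}\pi(S)\big(g(U)-g(U^i)\big)^2 .
\]
Write $g(S)$ as $g(S')$ plus the increments along the route. The Cauchy--Schwarz inequality gives
\[
 \mu_{t'}(S)=\pi(S)g(S)^2\le2e^{-2n}\mu_{t'}(S')+2^{n+2}e^{B/T}\sum_{\text{steps}}(\sqrt j-\sqrt{j'})^2 .
\]
The spins outside $\Lambda$ do not change, so each end point and each step is used by at most $2^n$ starting configurations. Summation yields
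\begin{equation}\label{muA}
 \mu_{t'}(\mathcal A)\le2e^{-n}+4^{n+1}e^{B/T}\sum_{i\in\Lambda}\mathcal I_i(t').
\end{equation}

\emph{Step 3: averaging.} Let a bar denote the average over $\mu_{t'}$, the couplings and the $N$ positions of $\Lambda$. By (\ref{diss}) and (\ref{muA}), the probability that $\Lambda$ is not good or that $S\in\mathcal A$ is at most
\[
 \frac1n+2e^{-n}+\frac{n\,4^{n+1}e^{B/T}}{Tt}.
\]
Since $T\ln(1/T)\le1$, this is at most $3/n$ whenever
\begin{equation}\label{cond}
 T\ln t\ge C_2\big((\ln\ell)^2+T\ell^2\big)
\end{equation}
for a suitable absolute constant $C_2$. Assume (\ref{cond}). We always have $\Delta_\Lambda\le2\sum|J_e|$, the sum running over the at most $3n$ bonds that touch $\Lambda$. Hence $\overline{\Delta_\Lambda^2}\le(6n)^2$. Using $\overline W\le4\ell$, and Cauchy--Schwarz on the exceptional event, we get
\[
 \overline{\Delta_\Lambda}\le16\ell+B+2nT+6n\sqrt{3/n}\le C(\ell+T\ell^2).
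\]

Let $H_\Lambda$ be the energy of the bonds inside $\Lambda$, and let $S^0$ now be a ground state of the whole system. Replacing $S$ by $S^0$ in $\Lambda$ shows that $H_\Lambda(S)-H_\Lambda(S^0)\le\Delta_\Lambda(S)+2W$. Each bond lies inside $\ell(\ell-1)$ of the squares. Therefore $\ell(\ell-1)\,\varepsilon(t')\le\overline{\Delta_\Lambda}+8\ell$. Finally, $F(t)\le F(t')$ implies $\varepsilon(t)\le\varepsilon(t')+T\ln2$. Altogether
\begin{equation}\label{epsl}
 \varepsilon(t)\le C(1/\ell+T).
\end{equation}

Take $c=(2C_2)^{-1/2}$ and let $\ell$ be the integer part of $\min\{e^{c\sqrt{T\ln t}},T^{-1/2},L-1\}$. If $\ell\ge2$ and $T\ln t\ge2C_2$, then (\ref{cond}) holds and (\ref{epsl}) gives (\ref{delta}). Otherwise $\delta$ is bounded below by a positive constant, and (\ref{delta}) follows from $\varepsilon\le4$.
\end{proof}

\section{Remanent magnetization and domain growth in the 2D model}\label{growth}

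We now start from uniformly random spins, independent of the couplings. As in Ref.~\cite{kssr}, the remanent magnetization is
\begin{equation}
 M(t)=\frac1N\sum_i\big[\langle S_i(t)S_i(0)\rangle\big]_{av}.
\end{equation}
By gauge symmetry it equals the magnetization after a start from the fully polarized state.

To measure the size of relaxed regions, let $P_r(t)$ be the probability that $\Delta_\Lambda(S(t))>0$ for a randomly placed $r\times r$ square $\Lambda$, averaged over the couplings. It is the probability that the square still contains a droplet, of any shape, whose reversal lowers the energy. Let $\xi(t)$ be the largest $r\le L-1$ with $P_r(t)\le1/2$, or $0$ if there is none. This length compares a region with its exact ground state for the current surrounding spins. It is not the same as the length in Ref.~\cite{kssr}, which is defined by the overlap with a replica or with the global ground state.

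\begin{theorem}\label{thmM}
With $\delta$ as in (\ref{delta}), and for $1\le r\le L-1$,
\begin{equation}
 |M(t)|\le C\delta^{1/6},\qquad P_r(t)\le Cr^2\delta^{1/3}.
\end{equation}
In particular, for every $b>0$,
\begin{align}
 \limsup_{T\to0}\ \limsup_{L\to\infty}\ |M(e^{b/T})|&\le Ce^{-c\sqrt b},\label{Mb}\\
 \liminf_{T\to0}\ \liminf_{L\to\infty}\ \xi(e^{b/T})&\ge c\,e^{c\sqrt b}-1 .\label{xib}
\end{align}
\end{theorem}

\begin{proof}
Both bounds rest on the scarcity of low-energy configurations. For an auxiliary $\beta>0$ let $Z_\beta=\sum_Se^{-\beta(H(S)-E_0)}$. Let $\pi_\beta$ be the corresponding Gibbs measure and $\rho_e$ the mean of $S_iS_j$ in it, for $e=\langle ij\rangle$. Gaussian integration by parts gives $\beta[1-\rho_e^2]_{av}=[J_e\rho_e]_{av}\le1$. A sign with mean $\rho$ has entropy at most $\sqrt{1-\rho^2}$, and the $2N$ bond variables determine $S$ up to a global flip. Hence
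\[
 [\ln Z_\beta]_{av}\le[\Ent(\pi_\beta)]_{av}\le\ln2+2N\beta^{-1/2}.
\]
Choosing $\beta=\delta^{-2/3}$ and using Theorem \ref{thmE}, we obtain
\begin{equation}\label{kappa}
 \kappa:=\frac1N\big[\beta(\langle H\rangle_t-E_0)+\ln Z_\beta\big]_{av}\le C\delta^{1/3}.
\end{equation}

The Gibbs variational principle gives $[\Ent(\mu_t)]_{av}\le N\kappa$. For fixed couplings, the relative entropy of the joint law of $S(0)$ and $S(t)$ with respect to the product of its marginals is at most $\Ent(\mu_t)$. Under this product the signs $S_i(t)S_i(0)$ are independent and uniform. The entropy inequality therefore gives, for real $\lambda$,
\[
 \lambda\sum_i\langle S_i(t)S_i(0)\rangle\le\Ent(\mu_t)+N\ln\cosh\lambda .
\]
Averaging, we find $\lambda M\le\kappa+\lambda^2/2$. The choice $\lambda=M$ yields $M^2\le2\kappa$.

For the second bound take $\lfloor L/(r+1)\rfloor^2\ge N/(16r^2)$ disjoint $r\times r$ squares, no two of them joined by a bond. Suppose that $k$ of them have $\Delta_\Lambda(S)>0$. Optimizing the spins in any subfamily of these gives $2^k$ distinct configurations of energy at most $H(S)$. Thus $k\ln2\le\beta(H(S)-E_0)+\ln Z_\beta$. Averaging over $S$, the couplings and the translates of the family gives $P_r(t)\ln2\le16r^2\kappa$.

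Finally, $P_r(t)\le1/2$ for all $r\le c\,\delta^{-1/6}$, and (\ref{Mb}) and (\ref{xib}) follow by taking the limits in $\delta$.
\end{proof}

Since $T_g=0$ is expected in two dimensions, the limit $T\to0$ at fixed $b=T\ln t$ is the regime in which activated scaling is supposed to apply. There the droplet theory predicts powers of $b$, which (\ref{Mb}) and (\ref{xib}) exclude for every $\psi>0$. Algebraic laws with exponents proportional to $T$ are exponentials in $b$ and are compatible with our bounds. Table \ref{tab} collects the comparison.

\begin{table}[h]
\begin{tabular}{|l|c|c|c|}
\hline
 & Droplet theory \cite{fh} & Proposed in \cite{kssr} & Proved here in 2D\\
\hline
Energy barrier & $L^\psi$ & $\ln L$ & $2\sqrt{\ln L}\le B_L\le C(\ln L)^2$\\
Size of relaxed regions & $b^{1/\psi}$ & $e^{\mathrm{const}\cdot b}$ & $\xi\ge c\,e^{c\sqrt b}-1$\\
Remanent magnetization & $b^{-\mathrm{const}/\psi}$ & $e^{-\mathrm{const}\cdot b}$ & $|M|\le Ce^{-c\sqrt b}$\\
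\hline
\end{tabular}
\caption{The two scaling pictures and the rigorous bounds, with $b=T\ln t$. The last two bounds refer to the limits in (\ref{Mb}) and (\ref{xib}).}
\label{tab}
\end{table}

\section{Conclusion}

We have shown that the two-dimensional Gaussian spin glass has barrier exponent $\psi=0$, and that after a deep quench it relaxes faster than any power of $T\ln t$. The reason for the small barriers, which Ref.~\cite{kssr} asked for, has two parts. Frustration makes it possible to join any two plaquettes by a piece of domain wall whose energy is $O(\ln L)$. Planarity makes it possible to reverse any domain while keeping only $O(\ln L)$ such pieces at a time.

We have not proved the exact algebraic laws of Ref.~\cite{kssr}. Theorem \ref{thmB} leaves the true growth of $B_L$ between $(\ln L)^{1/2}$ and $(\ln L)^2$. If $B^*$ in Lemma \ref{lemT} could be replaced by $C\ln L$, the remaining arguments would give $t^{-cT}$ in place of $\exp(-c\sqrt{T\ln t})$. Our dynamical bounds contain a power of $T$, so they do not describe the limit $t\to\infty$ at fixed temperature, and they do not address the $t/t_w$ scaling of the autocorrelation. The barrier construction relies on planarity, and the three-dimensional case remains open.

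\end{document}
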